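# Genus two slices and the realization problem for the Thurston norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Thurston proved that every norm on $\mathbb R^2$ taking even values on $\mathbb Z^2$ is the Thurston norm of a closed 3–manifold. We prove that the corresponding statement is false in rank three and in every higher rank, so that Thurston's theorem is sharp. Equivalently, in these ranks there are symmetric even lattice polytopes that are not the convex hull of the Floer basic classes of any closed 3–manifold. The proof cuts a manifold along surfaces of genus two and uses an analogue of a topological field theory, in which a surface is assigned a tree and a cobordism a partial isometry.

## 1 Introduction

In [15], Mark computes the Seiberg–Witten invariants of a closed 3–manifold $X$ with $b_1\geq 1$ by cutting $X$ along a level surface of a circle-valued Morse function. Donaldson's field theory [5] assigns a linear map to the resulting cobordism. Mark identifies its trace with the count of flow lines of Hutchings and Lee [11], and hence with torsion. When $b_1>1$, a slice $S$ of genus $g$ can contribute only in spin$^c$ structures with $|\langle c_1,S\rangle|\leq 2g-2$. The invariants are therefore supported in the dual unit ball of the Thurston norm. Kronheimer and Mrowka [14] and Ozsváth and Szabó [17] showed that refined versions of the invariants recover this ball exactly.

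One would like to know which polytopes arise in this way. The question goes back to the paper in which Thurston introduced the norm [20]. On a closed manifold the norm takes even values on integral classes, and Thurston proved that in rank two there is no other restriction. Sane [19] records the question of whether parity suffices in higher rank and realizes a family of examples. Cigna [4] describes the norms of graph manifolds. See also [18] and the survey [13].

We determine exactly the ranks in which parity suffices for closed manifolds: it does so if and only if the rank is at most two.

The obstruction comes from following Mark's procedure with a slice of genus two, keeping track of minimal surfaces instead of monopoles. The possible intersections of a surface with the slice form a tree, and the cobordisms that we meet act on these trees by partial isometries. We write down about $2^m$ norms, with coefficients polynomial in $m$, whose dual balls share a primitive edge. This edge forces the relevant part of any realizing manifold to be described by $O(\log m)$ bits. Almost none of the norms can then occur.

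**Remark 1.1.** The argument is a count, so it shows that almost every member of an explicit family is not realized without singling out one member. It concerns closed manifolds, with no assumption of irreducibility or hyperbolicity. We make no claim about manifolds with boundary or about multiples of these norms.

## 2 Statement of results

### 2.1 The Thurston norm

For a compact surface $U$, let $\chi_-(U)$ be the sum of $-\chi$ over the components with $\chi<0$. For a compact oriented 3–manifold $W$ and $e\in H^1(W;\mathbb Z)$, the Thurston norm $\|e\|_W$ is the least value of $\chi_-$ on a surface dual to $e$. It extends to a seminorm on $H^1(W;\mathbb R)$.

Call a norm on $\mathbb R^n$ *admissible* if it takes even integer values on $\mathbb Z^n$. It is *realized* by a closed connected oriented 3–manifold $X$ if some isomorphism $\mathbb Z^n\cong H^1(X;\mathbb Z)$ carries it to the Thurston norm.

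### 2.2 A family of norms

Fix $n\geq3$ and $m\geq2$, and put $H=4m^2$. Write $e=(s,\beta,\gamma,z_1,\dots,z_{n-3})$ and
$$u(e)=(2m+3)\beta+\gamma .$$
For each of the $2^{m-2}$ sets $J$ with $\{0,1,2\}\subset J\subset\{0,\dots,m\}$, define an admissible norm by
$$\|e\|_J=2\max\Big(|s|,\ |s+u(e)|,\ \max_{j\in J}|j\beta+(H-j^2)\gamma|,\ \max_i m|z_i|\Big).\tag{1}$$
Its dual ball is $2Q$, where $Q$ is the convex hull of the linear forms in (1) and their negatives.

Let $\Lambda\cong\mathbb Z^3$ be the sublattice $z=0$. We use the following elements of $\Lambda$:
$$a=(1,0,0),\qquad b_0=(0,0,1),\qquad c=(0,-1,2m+3),$$
$$b=(-2m-3,\,2,\,0),\qquad b'=(-H(2m+3)-1,\,2H,\,2),$$
$$e_j=(2m+3)\,(0,4j,2)\qquad(0\leq j\leq m).$$
The face of $Q$ on which $a$ is maximal is a segment with primitive direction $u$. The classes $b_0,c$ form a basis of $\Lambda/\mathbb Za$, with $u(b_0)=1$ and $u(c)=0$. Modulo $a$ we have
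$$e_j\equiv\big(2j(2m+3)+1\big)\,b+2c\equiv(2m+3)\big(b'+(2j-H)\,b\big).\tag{2}$$
Put $\eta(e)=\min_{s\in\mathbb Z}\|e+sa\|_J$.

**Lemma 2.1.** *The norm $\|\cdot\|=\|\cdot\|_J$ has the following properties.*

1. *$\|a\|=2$, and every integral class outside $\mathbb Za$ has norm at least $m$.*
2. *For $e\in\Lambda$ and large $s$, we have $\|e+sa\|+\|e-sa\|=4s+2|u(e)|$ and $\|sa\pm c\|=2s$.*
3. *$\|b\|=u(b)$ and $\|b'\|=u(b')$.*
4. *There is an integer $s_j$ with $\|e_j+sa\|=\eta(e_j)+2(s-s_j)$ for all $s\geq s_j$.*
5. *$\eta(e_j)=4(2m+3)(H+j^2)$ if and only if $j\in J$.*

*Proof.* These follow from (1). For (3), note that $2Hj+2(H-j^2)\leq H(2m+3)$. For (5), use $2ji+H-i^2=H+j^2-(i-j)^2$ and $2j(2m+3)+1<2H$. ∎

### 2.3 Results

**Theorem 2.2.** *For each $n\geq3$ there is a constant $C$ such that, for every $m\geq 2$, at most $m^C$ of the $2^{m-2}$ norms $\|\cdot\|_J$ are realized.*

**Theorem 2.3.** *Every admissible norm on $\mathbb R^n$ is the Thurston norm of a closed oriented 3–manifold if and only if $n\leq2$.*

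**Corollary 2.4.** *For each $n\geq3$ there is a centrally symmetric $n$–dimensional polytope with vertices in $2\mathbb Z^n$ that is not, for any closed oriented 3–manifold, the convex hull of the Chern classes of the spin$^c$ structures with nonzero totally twisted $\widehat{HF}$.*

Section 3 reviews the facts about surfaces that we need, and Section 4 constructs the tree attached to a slice. Section 5 decomposes a realizing manifold into two cobordisms and expresses $\eta$ in terms of two partial isometries. Section 6 contains estimates on the lengths of curves, one of which is proved in Section 9. Theorem 2.2 is proved in Section 7, and the other two results in Section 8.

## 3 Review of surfaces in 3–manifolds

Surfaces are compact, co-oriented and properly embedded unless they are called singular. In an irreducible manifold with incompressible boundary, a surface is *essential* if it is incompressible and boundary-incompressible and has no sphere, disk or boundary-parallel annulus components. We use the following standard facts.

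**(S1)** In a connected manifold, a surface dual to $ke$, $k\geq1$, is a disjoint union of $k$ surfaces dual to $e$ [20, Lemma 1].

**(S2)** A closed singular surface dual to $e$ has $\chi_-\geq\|e\|$, and $\|e\|$ is half the Gromov norm of the dual homology class [8, Corollary 6.18].

**(S3)** Two essential surfaces can be put in *efficient position*: their boundaries intersect minimally, and each arc or circle of intersection is essential in both. Their oriented sum then has no spheres or disks. Classes and Euler characteristics add.

**(S4)** Suppose a surface meets a closed incompressible surface in two adjacent parallel essential curves with opposite co-orientations. Surgery along the annulus between them *cancels* the two curves, without changing the class or the Euler characteristic.

**(S5)** An irreducible manifold with incompressible boundary has a characteristic submanifold, a union of $I$–bundles and Seifert pieces into which every essential annulus or torus can be isotoped [12]. The remaining pieces, apart from regions between parallel frontier components, are hyperbolic with totally geodesic boundary and with cusps along the frontier. For a closed manifold, the norm is the sum of the norms of the restrictions to the JSJ pieces. On a Seifert piece it is the absolute value of a linear form [6].

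Until the end of Section 7, and again in Section 9, $X$ is a manifold realizing $\|\cdot\|=\|\cdot\|_J$.

**Lemma 3.1.** *We may assume that $X$ is irreducible. Every singular torus in $X$ is null-homologous.*

*Proof.* The second statement follows from (S2), since $\|\cdot\|$ is nondegenerate. For the same reason there is no $S^1\times S^2$ summand. The norm is additive under connected sum, so summands with $b_1=0$ can be discarded.

Suppose $X=X_1\#X_2$ with both Betti numbers positive, so that $Q=Q_1\times Q_2$. Since $\|a\|=2$ and norms are even, we may assume $a\in H^1(X_1)$. The face of $Q$ on which $a$ is maximal then contains a translate of $Q_2$, so $Q_2$ is a segment parallel to $u$. Since $u(c)=0$, the face on which $c$ is maximal contains a segment. But by (1) that face is the single vertex indexed by $j=0$. ∎

A closed surface in $X$ is *taut* if it minimizes $\chi_-$ in its class and has no sphere or torus components. Taut surfaces are incompressible. A taut surface dual to $a$ is connected of genus two, and we call it a *slice*.

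## 4 A tree attached to a slice

Let $S$ be a closed hyperbolic surface of genus two and let $e\in H^1(S;\mathbb Z)$. Let $\tilde S\to S$ be the associated $\mathbb Z$–cover, which may be disconnected.

A *state* is an isotopy class of co-oriented multicurves dual to $e$, with no trivial components, in which parallel components have parallel co-orientations. A state determines, up to a constant, an integer-valued function on $\tilde S$ that increases by one across each lifted curve. Let $\tau$ be the deck transformation that lowers this function by one. The region $E$ where the function is nonnegative has compact frontier, which we take to be geodesic, and $E\subset\tau E$. We call such a region a *cut*. States correspond bijectively to $\tau$–orbits of cuts.

Cuts form a lattice under inclusion. The meet $E\wedge F$ is obtained from $E\cap F$ by discarding disks and annuli and taking convex cores. The join $E\vee F$ is obtained by applying this operation to the complements.

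Define the *height* $h(E)$, up to an additive constant, as the area of $E$ divided by $2\pi$, measured relative to a fixed cut. Differences of heights are integers and can be computed from Euler characteristics. A strict inclusion strictly increases height, and $h(\tau E)=h(E)+2$.

**Lemma 4.1.** *For cuts $E,F$, let $k$ be maximal and $l$ minimal such that $\tau^kE\subset F\subset\tau^lE$. Then*
$$h(F)-h(E)=k+l .$$
*The heights of the cuts $F\wedge\tau^jE$, for $k\leq j\leq l$, increase by one at each step.*

*Proof.* Suppose $F\wedge\tau^jE\subset\tau^{j-1}E$. Translating by $\tau$ and using $F\subset\tau F$ gives $F\wedge\tau^{j+1}E\subset\tau^jE$. Hence $F\wedge\tau^{j+1}E\subset F\wedge\tau^jE\subset\tau^{j-1}E$. By induction $F\subset\tau^{j-1}E$, and so $j>l$.

The chain $F\wedge\tau^jE$ is therefore strictly increasing for $k\leq j\leq l$. This gives $h(F)\geq h(E)+2k+(l-k)$. Exchanging $E$ and $F$ gives the opposite inequality. ∎

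Join two states by an edge if they have cuts $E\subset F$ with $h(F)=h(E)+1$. By Lemma 4.1 we then have $F\subset\tau E$, so this relation is symmetric. Call the resulting graph $\mathcal T(S,e)$.

**Proposition 4.2.** *The graph $\mathcal T(S,e)$ is a tree. In the notation of Lemma 4.1, the distance between two states is $d=l-k$, and the geodesic between them consists of the states of the cuts $F\wedge\tau^jE$. The hyperbolic length of any state on this geodesic is at most the sum of the lengths of its endpoints.*

*Proof.* Fix $E$. A neighbor of the state of $F$ has a cut $F'$ with $\tau^{-1}F\subset F'\subset F$ and $h(F')=h(F)-1$. By Lemma 4.1, passing from $F$ to $F'$ lowers exactly one of $k,l$ by one.

If it lowers $l$, then $l>k$ and $F'\subset F\wedge\tau^{l-1}E$. Comparing heights shows that this inclusion is an equality. Thus each state other than that of $E$ has exactly one neighbor at which $l-k$ is smaller, and $l-k$ is larger at every other neighbor. This proves the first assertions. The last holds because taking convex cores does not lengthen the frontier. ∎

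The tree is a version of the complex of cycles of Bestvina, Bux and Margalit [3] and Hatcher [10], with bounding multicurves allowed. Its description by $k$ and $l$ is modelled on the Bruhat–Tits tree of $GL_2$.

If $E\subset F$, the closure of $F\setminus E$ can be tilted in $\tilde S\times I$ so that it projects to an embedded surface in $S\times I$ joining the two states. This surface has $\chi_-=h(F)-h(E)$. In particular, two states at distance $d$ are joined by a surface with $\chi_-=d$.

Now suppose that disjoint slices cut $X$ into cobordisms $W_1,\dots,W_r$, and let $e\in H^1(X;\mathbb Z)$. The co-orientation of the slices gives each $W_i$ a bottom and a top. Work in the $\mathbb Z$–cover of $X$ defined by $e$, and fix a height function over each slice.

A surface $U\subset W_i$ dual to $e$ is *reduced* if it has no spheres or disks and meets each end in a state. It then determines cuts $E^-$ at the bottom and $E^+$ at the top, up to simultaneous translation. Put
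$$\Delta(U)=h(E^+)-h(E^-).$$
We call $U$ *minimal* if it is reduced, has no torus components, and has $\chi_-(U)=\|e\|_{W_i}$. Minimal surfaces exist and are essential.

Take reduced surfaces $U_i\subset W_i$. At each slice, translate the cut on one side until it contains the cut on the other, and insert the tilted surface. Each extra translation adds a copy of $a$ to the class. For all large $s$ we obtain closed surfaces dual to $e\pm sa$, without spheres, with
$$\chi_-=2s+\sum_i\big(\chi_-(U_i)\mp\Delta(U_i)\big).\tag{3}$$
We call these the *upward* and *downward closures*.

Conversely, a taut surface dual to $e+sa$ can be made to meet the slices in states, by isotopy and (S4). Its pieces then satisfy $\sum\Delta(U_i)=2s$, so (3) holds for it with the upper sign.

## 5 Standardization of $X$

**Lemma 5.1.** *There are slices $S_1,S_2$ cutting $X$ into a cobordism $L$ from $S_1$ to $S_2$ and a cobordism $N$ from $S_2$ to $S_1$, and there are taut surfaces $T,T'$ dual to $b,b'$, with the following properties.*

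1. *For $e\in\Lambda$, we have $\|e\|_L=|u(e)|$ and $\|e\|_N=0$.*
2. *$T$ and $T'$ meet $L$ and $N$ in minimal surfaces.*
3. *The curves in which $S_1,S_2,T,T'$ meet any given JSJ torus of $X$ all have the same slope.*

*Proof.* A torus $\Theta\subset X$ is null-homologous, so $H^1(X)\to H^1(\Theta)$ has rank at most one. By (S4), each class has a taut representative meeting each JSJ torus in coherently oriented curves. The slope of these curves depends only on the torus.

Choose such representatives $T,T'$ for $b,b'$, and $A_\pm$ for $sa\pm c$ with $s$ large. Arrange that their curves on the tori are disjoint. The isotopies and cancellations below preserve property (3).

Put $A_+$ and $A_-$ in efficient position. Their oriented sum $\Sigma$ is dual to $2sa$ and has $\chi_-=4s$. By (S1) it consists of $2s$ slices and some tori. The slices cut $X$ into cobordisms $W_1,\dots,W_{2s}$.

We recover $A_+$ by taking subsurfaces of $\Sigma$ bounded by essential curves and joining them by one annulus for each double curve. (This device appears in [16, 1].) Thus $A_+$ meets the interior of each $W_i$ in annuli, and $\|c\|_{W_i}=0$. Since $a$ restricts to zero on $W_i$, it follows that
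$$\|e\|_{W_i}=k_i\,|u(e)|\qquad(e\in\Lambda),$$
where $k_i=\|b_0\|_{W_i}$ is an integer.

Make $T$ and $T'$ meet the slices in states. Then $\sum k_i\,u(b)\leq\|b\|=u(b)$, so $\sum k_i\leq1$. Adding the two cases of (3) and using Lemma 2.1(2) gives $\sum k_i\geq1$. Hence one $k_i$ equals $1$ and the rest vanish.

Let $L$ be the corresponding cobordism and $N$ the union of the others. All of the negative Euler characteristic of $T$ and $T'$ lies in $L$, so they meet $N$ in annuli. Since $a,b,b'$ span $\Lambda\otimes\mathbb Q$, properties (1) and (2) follow. ∎

Fix $e\in\Lambda$. Apply (3) to minimal surfaces in $L$ and $N$. The complexities of the two closures add up to $4s+2|u(e)|$, so by Lemma 2.1(2) both closures are norm-minimizing.

Let $W$ be $L$ or $N$, and normalize the heights at its ends so that $\Delta=0$ on one minimal surface. Replacing that surface by any reduced $U\subset W$ in the two closures gives
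$$\chi_-(U)\geq\|e\|_W+|\Delta(U)|.\tag{4}$$
Call $U$ *ascending* if $\chi_-(U)=\|e\|_W+\Delta(U)$. Equivalently, its upward closure with a minimal surface in the other cobordism is norm-minimizing. Define *descending* in the same way. A minimal surface is both ascending and descending. We write $E^-\to E^+$ if $(E^-,E^+)$ is the pair of cuts of an ascending surface.

**Lemma 5.2.** *Let $U,V\subset W$ be essential ascending surfaces, with cuts $E^\pm$ and $F^\pm$. Then*
$$E^-\wedge F^-\to E^+\wedge F^+\qquad\text{and}\qquad E^-\vee F^-\to E^+\vee F^+.$$

*Proof.* Put $U,V$ in efficient position. In the cover of $W$ they bound regions $Z,Z'$ that meet the ends in $E^\pm,F^\pm$. The frontiers of $Z\cap Z'$ and $Z\cup Z'$ project to embedded surfaces $U_\wedge$ and $U_\vee$ dual to $e$.

Their boundaries may contain trivial circles. We can still form their upward closures, computing heights by Euler characteristic. By inclusion–exclusion, the two closures have total Euler characteristic $-2\|e+sa\|$.

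Suppose that neither closure contains a sphere. Then both are norm-minimizing. Discard any tori that meet the slices only in trivial circles, remove the other trivial circles by isotopy, and apply (S4). This replaces intersections and unions of cuts by meets and joins, and the parts left in $W$ are ascending.

It remains to exclude spheres. We treat $U_\wedge$; the case of $U_\vee$ is the same with the ends exchanged. A sphere meets the slices in trivial circles, so it consists of a component of $U_\wedge$ together with disk components of $E^-\cap F^-$.

The double arcs and curves divide this component into faces. If there are $r$ double arcs, there are at most $r/2$ disks, since each disk has at least four corners. Hence
$$2\leq\sum\chi(\text{face})-r/2 .$$
Some face is therefore a disk, say one lying in the lift of $V$. Intersect it with the smallest translate of $Z$ that it enters, and take a component. We obtain a disk $D\subset V$ with interior disjoint from $U$. Its boundary consists of arcs in $U$ and arcs in the bottom of $W$, and along all the arcs in $U$ the co-orientation of $U$ points toward $D$.

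Take the upward closure of $U$, and form its oriented sum with a slice just inside the bottom of $W$. The result $\bar U$ is norm-minimizing. After trimming, $D$ is a disk that meets $\bar U$ exactly in its boundary.

The curve $\partial D$ cannot be essential on a torus component of $\bar U$. If it were, it would cross an annulus of the slice between two oppositely co-oriented curves of $\partial U$, and $U$ is reduced. So $\partial D$ bounds a disk in $\bar U$. The curves of $\partial U$ cut this disk into pieces, and an outermost piece is a bigon lying in $U$ or in the slice. This contradicts efficient position. If $\partial D$ has no corners, then $D$ itself gives the contradiction. ∎

**Proposition 5.3.** *The pairs of states bounding minimal surfaces in $W$ form the graph of an isometry $f_W$, from a nonempty subtree of the bottom tree onto a subtree of the top tree. If $U$ is ascending, with boundary states $\sigma^\pm$, then there is a state $y$ in the domain of $f_W$ such that*
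$$\chi_-(U)\geq\|e\|_W+d(\sigma^-,y)+d(f_Wy,\sigma^+).\tag{5}$$

*Proof.* Let $(E^-,E^+)$ and $(F^-,F^+)$ come from minimal surfaces, with $h(E^-)=h(E^+)=0$. By Lemma 5.2 and its descending version, each pair
$$(F^-\wedge\tau^jE^-,\ F^+\wedge\tau^jE^+)$$
bounds both an ascending and a descending surface. By (4) its two heights agree, so it bounds a minimal surface.

The integers $k,l$ of Lemma 4.1 can be read from these heights, so they are the same at the two ends. Proposition 4.2 now gives the first statement.

For the second, let $G^\pm$ be the cuts of $U$. Among all ascending surfaces whose cuts satisfy $G^-\subset Y^-$ and $Y^+\subset G^+$, choose one with least $\chi_-$ and no torus components.

This surface is essential. A compression would contradict (4). A boundary compression would lower $\chi_-$ by one and change one cut by a band. By (4) it would have to lower $\Delta$, so it would enlarge $Y^-$ or shrink $Y^+$, contrary to our choice.

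Let $l$ be minimal with $Y^-\subset\tau^lE^-$, and let $k$ be maximal with $\tau^kE^+\subset Y^+$. If $l\leq k$, then $(\tau^kE^-,\tau^kE^+)$ is one of the competitors, so the chosen surface is minimal.

Suppose $l>k$. By Lemma 5.2, both $(Y^-\vee\tau^kE^-,\,Y^+)$ and $(Y^-,\,Y^+\wedge\tau^lE^+)$ are competitors. Our choice forces $\tau^kE^-\subset Y^-$ and $Y^+\subset\tau^lE^+$. Lemma 4.1 then gives $h(Y^-)\geq k+l\geq h(Y^+)$, so the chosen surface is again minimal.

Thus $h(Y^-)=h(Y^+)$, and
$$\chi_-(U)=\|e\|_W+\big(h(Y^-)-h(G^-)\big)+\big(h(G^+)-h(Y^+)\big).$$
Each bracket is at least the distance between the corresponding states. This proves (5). ∎

The following formula plays the role of the trace formula in [15].

**Corollary 5.4.** *For $e=e_j$,*
$$\eta(e)=u(e)+\min_{y,z}\ \big[\,d(f_Ly,z)+d(f_Nz,y)\,\big],\tag{6}$$
*where $y$ and $z$ range over the domains of $f_L$ and $f_N$.*

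*Proof.* Given $y$ and $z$, join the corresponding minimal surfaces by tilted surfaces near the slices. This proves "$\leq$".

Conversely, take a taut surface dual to $e+s_ja$ that meets the slices in states. By Lemma 2.1(4) its upward closures are norm-minimizing, so its pieces in $L$ and $N$ are ascending. Apply (5) to both pieces and use the triangle inequality. ∎

## 6 Preliminary calculations

From now on, *bounded* means bounded by a constant depending only on $n$, and *polynomial* means at most $m^C$ for such a constant $C$. We may assume that $m$ is large. By Lemma 2.1(1), a class of bounded norm is then a multiple of $a$.

**Lemma 6.1.** *The surfaces $T,T'$ can be chosen to satisfy Lemma 5.1(2) and the following condition. On each of $S_1,S_2$, their states $\omega,\omega'$ have polynomially many components, and the geometric intersection number $i(\omega,\omega')$ is polynomial.*

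We postpone the proof to Section 9.

Consider the characteristic submanifold of $L$ or $N$. Each of its $I$–bundles over a base with $\chi<0$ is a product running from bottom to top. Otherwise its horizontal boundary would lie in one slice, and exchanging this for the vertical boundary would lower the complexity of that slice.

By Lemma 5.1(1), the restriction of $c$ to $L$ is dual to a union $V_c$ of essential annuli. We place these in the characteristic submanifold. Two annuli with the same boundary differ by a singular torus, so we may assume that $V_c$ has boundedly many parallel classes.

Let $P\subset L$ be the union of the following:

- the characteristic $I$–bundles whose bases have $\chi<0$;
- product neighborhoods of the other frontier annuli and of the other annuli of $V_c$, one for each parallel class;
- any remaining complementary region that is an $I$–bundle over an annulus or a Möbius band.

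Then $P$ is an $I$–bundle over a surface of bounded topology, and $V_c\subset P$. Let $\Gamma$ be the closure of $L\setminus P$, and let $\mathcal A=P\cap\Gamma$, a bounded collection of annuli. Each component of $\partial\Gamma$ is a torus or lies in a hyperbolic piece of $L$.

Let $U\subset L$ be a minimal surface for a class $e\in\Lambda$ with $u(e)>0$. Isotope it to meet $\mathcal A$ and the frontier tori minimally. Then $U\cap P$ is vertical, apart from horizontal components that miss $\partial L$. For a component $F$ of $U\cap\Gamma$ or $U\cap P$, put
$$\mu(F)=-\chi(F)+\tfrac12\,\#\{\text{arcs of }F\cap\mathcal A\}.$$
These numbers are nonnegative and add up to $u(e)$. A component of $U\cap\Gamma$ that contains an arc of $U\cap\mathcal A$ has $\mu>0$.

**Lemma 6.2.** *There is a triangulation of $\partial\Gamma$ with boundedly many simplices, in which $\mathcal A$ is a subcomplex, with the following property. For every $U$ as above, each component of $U\cap\Gamma$ has bounded topological type and boundary of bounded length.*

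*Proof.* Write $e\equiv u(e)\,b_0+tc$ modulo $a$. The oriented sum of $U$ with $-tV_c$ agrees with $U$ in $\Gamma$, and all its pieces have $\mu\geq0$. By (S1) it splits into $u(e)$ surfaces dual to $b_0$. Each has $\chi_-\geq1$, and their total is $u(e)$, so each has $\chi_-=1$.

Hence every component $F$ of $U\cap\Gamma$ has $\mu(F)\leq1$. This bounds its topology and shows that it has at most four arcs in $\mathcal A$.

*Torus components of $\partial\Gamma$.* Let $\Theta$ be one, and suppose that the curves of $U\cap\Theta$ are not parallel to the cores of $\mathcal A$. If $\Theta$ bounds a solid torus in $\Gamma$ and they are meridians, their slope is determined.

Otherwise they are coherently oriented. Indeed, surgery along the annulus between two adjacent opposite curves would lower the total of $\mu$ in $\Gamma$, preserve it in $P$, and create no spheres or disks. This would contradict minimality. Since $c$ vanishes on $\Gamma$, the slope of coherent curves is determined by $b_0|_\Theta$.

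So at most one slope other than that of the cores occurs on $\Theta$, and it crosses the cores at most four times.

*Hyperbolic pieces.* Here we use the area argument of Hass, Wang and Zhou [9]. Let $Z$ be such a piece. Its geodesic boundary $R=Z\cap\partial L$ has bounded area.

In the universal cover, the orthogonal projections to one boundary plane of the other boundary planes are disjoint disks and horodisks, as in [2]. The area bound therefore shows that, outside uniform neighborhoods of its cusps, $R$ has a collar of width bounded below. Truncate the annular cusps along flat annuli of a fixed small circumference. Their heights are then also bounded below.

A component of $F\cap Z$ with $\mu=0$ is parallel into the frontier. Any other component can be straightened, with geodesic boundary and an ideal vertex for each arc in $\mathcal A$, to a surface of area at most $2\pi$. Since it is essential, it crosses the whole collar along its boundary. Its area in the collar bounds the length of its boundary in the truncated $R$. Its area in the cusps bounds the length of its boundary in the flat annuli.

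Thus the curves in question have bounded length on the truncated boundary of $Z$. That surface consists of boundedly many pieces of bounded geometry and boundedly many long annuli, which such curves cannot cross. It therefore has a triangulation as required. ∎

For each oriented boundary and Euler characteristic occurring in Lemma 6.2, choose one component having them. Let $K_L$ be the complex obtained from $\partial L\cup P$ by attaching these boundedly many surfaces. It comes with a map to $L$.

Two components with the same oriented boundary differ by a closed singular surface of bounded complexity, and hence by a multiple of $a$. Consequently:

> $(*)$ Every $U$ as above can be replaced by a singular surface in $K_L$ with the same boundary and Euler characteristic. In a closed surface, this replacement changes the class only by a multiple of $a$.

We next triangulate $P$. Take the fibers in $\mathcal A$ to be paths of bounded length. Over a component of the base with $\chi<0$, the surfaces $T$ and $T'$ define two systems of arcs and curves. This component embeds essentially in $S_1$. By Lemma 6.1 the two systems have polynomially many components and, up to twisting about the boundary, polynomially many crossings. Extending their union to a cell decomposition and then simplifying it, we find a bounded triangulation in which both have polynomial length up to such twisting.

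At each annulus of $\mathcal A$, choose the twisting of the triangulation to follow $T$ if $T$ crosses that annulus, and to follow $T'$ otherwise. Then $\omega$ has polynomial length on both slices. So does $\omega'$, except possibly for twisting about curves that $\omega$ crosses, and this twisting is controlled by $i(\omega,\omega')$.

We have now given $K_L$ a triangulation with boundedly many simplices. Call a curve or state on $S_1$ or $S_2$ *short* if its length in this triangulation is polynomial. The states of $T$ and $T'$ are short. We may equally measure length in a hyperbolic metric depending only on the triangulation.

**Lemma 6.3.** *Let $e=e_j$.*

1. *Each of $L$ and $N$ contains a minimal surface dual to $e$ with short boundary.*
2. *A state $y$ in the domain of $f_L$ is short if and only if $f_Ly$ is short, with a change of the constant $C$.*

*Proof.* We begin with an observation. Take boundedly many annuli in $L$ whose boundaries have bounded length. The integer combinations of them with null-homologous boundary are generated by bounded combinations. Each generator closes up to a class of bounded norm, hence to a multiple of $a$, and so vanishes in $H^1(L)$. By linear algebra, a combination whose boundary has polynomial size in $H_1(\partial L)$ therefore has the same class as a combination with polynomial coefficients.

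(1) In $N$, take the oriented sum of copies of $T\cap N$ and $T'\cap N$ given by (2), and apply (S4).

In $L$, the class $c$ is a combination of vertical annuli in $P$ over a bounded generating set for the first homology of the base. Its boundary has polynomial size in homology, by (2) and the shortness of $\omega,\omega'$. By the observation, $c$ is dual to a union of annuli with short boundary. Add two copies of this union to $2j(2m+3)+1$ copies of $T\cap L$. By (2) and (S3), this gives the required surface after tidying the boundary with (S4).

(2) By symmetry it suffices to assume that $y$ is short. Let $U$ be a minimal surface with bottom $y$, positioned as above.

First delete the annular components of $U$ that have both ends on the top. What remains has polynomially many boundary curves, and polynomially many arcs in $\mathcal A$. Its boundary in $\partial\Gamma$ is controlled by Lemma 6.2. In the parts of $P$ with $\chi<0$, its top arcs are copies of its bottom arcs. Hence some product $\varphi_0$ of Dehn twists, along annuli of $\mathcal A$ that it crosses, makes its whole boundary short.

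The bottom was already short, so $\varphi_0$ acts on the bottom as a multitwist with polynomial exponents. Choose a product $\varphi_1$ of the same twists, with polynomial exponents, having the same action on the bottom. Applying $\varphi_1^{-1}\varphi_0$ gives a surface $U'$ with bottom $y$, short top, and $\chi_-(U')=u(e)$.

The difference $[U]-[U']$ is a combination of annuli of $\mathcal A$ and deleted annuli, in which the bottom curves cancel as oriented isotopy classes. All these annuli have their boundary curves parallel to curves of $\partial\mathcal A$. Such combinations are generated by boundedly many bounded ones, each of which can be cut and pasted to a union of annuli missing the bottom.

The boundary of $[U]-[U']$ has polynomial size in homology. By the observation, we can add a polynomial combination of these generators to $U'$ and restore the class $e$. This gives a minimal surface with bottom $y$ and short top. By Proposition 5.3, its top is $f_Ly$. ∎

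## 7 Proof of Theorem 2.2

We first show that the minimum in (6) is attained at short states.

Fix $e=e_j$. Write $(y_1,y_2)=(y,f_Ly)$ and $(z_2,z_1)=(z,f_Nz)$, so that the subscript names the slice. The quantity to be minimized is $d(y_1,z_1)+d(y_2,z_2)$. Let $(v_1,v_2)$ and $(w_2,w_1)$ be the short pairs for $L$ and $N$ provided by Lemma 6.3(1). Choose a minimizing pair with $y$ as close as possible to $v_1$, and then with $z$ as close as possible to $w_2$.

We claim that $y_i$ lies on the geodesic $[v_i,w_i]$ for at least one $i$. Suppose not. Move $y$ one step toward $v_1$, which is possible because the domain of $f_L$ is a subtree. For both $i$, this moves $y_i$ toward $v_i$ and also toward $w_i$.

If either $y_i$ moves closer to $z_i$, the sum does not increase, contrary to our choice. Otherwise $y_i\in[z_i,w_i]$ for both $i$. We can then also move $z$ one step toward $w_2$, and the two moves together leave both distances unchanged. This again contradicts our choice, and the claim follows.

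By Proposition 4.2 one of the $y_i$ is short, and by Lemma 6.3(2) both are.

If $z\neq w_2$, moving $z$ one step toward $w_2$ must increase the sum, and hence both of its terms. So in every case $z_i\in[y_i,w_i]$ for both $i$. Thus the $z_i$ are short as well.

For each $j$ we now have a closed surface realizing $\eta(e_j)$. It consists of a minimal surface in $L$, surfaces in collars of the two slices, and annuli in $N$ with short boundary.

Consider all of these annuli, for all $j$ together. Those that can be isotoped into characteristic $I$–bundles of $N$ with $\chi<0$ fill a product $B\times I$. Boundedly many of them already fill it, because increasing chains of essential subsurfaces of a slice have bounded length. The remaining annuli have boundedly many possible oriented boundaries. Choose one annulus for each; any other with the same boundary differs from it by a null-homologous torus.

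Let $K$ be obtained by attaching $B\times I$ and the chosen annuli to $K_L$. The natural map $K\to X$ induces a homomorphism
$$\theta\colon H_2(K)\longrightarrow H^1(X;\mathbb Z)/\mathbb Za=\mathbb Z^{n-1}.$$
Project the surfaces in the collars onto the slices, and apply $(*)$ in $L$. Each of our closed surfaces becomes a singular surface in $K$, with the same complexity and the same class modulo $a$. Together with (S2), this gives
$$\eta(e_j)=\min\{\chi_-(\Sigma)\ :\ \Sigma\to K\text{ a closed oriented singular surface},\ \theta[\Sigma]=e_j\}.\tag{7}$$
By Lemma 2.1(5), the pair $(K,\theta)$ determines $J$. It remains to count these pairs up to homotopy equivalence.

There are boundedly many possibilities for the triangulated complex $K_L$ with its subcomplexes $S_1,S_2$. On each slice there are polynomially many short simple curves, as one sees from normal coordinates.

The attachment of $B\times I$ is described by a bounded filling family of short oriented curves on $S_2$, the corresponding short curves on $S_1$, and a homeomorphism between the filled subsurfaces that matches the two families. By the Alexander method, there are boundedly many such homeomorphisms up to isotopy. The other annuli are described by boundedly many short curves. Hence there are polynomially many possibilities for $K$.

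Finally, fix $K$. The group $H_1(B)$ is generated by boundedly many loops in the union of the filling curves. Each meets those curves polynomially many times, and so is short at both ends of $B\times I$.

It follows that $H_2(K)$ is computed by a linear system of bounded size with polynomial coefficients. So it has a bounded generating set, depending only on $K$, represented by cycles with polynomially many simplices. By (S2), the images of these generators in $X$ have polynomial norm. By (1), their images under $\theta$ have polynomial coordinates. There are therefore polynomially many possibilities for $\theta$.

Thus at most $m^C$ sets $J$ are realized when $m$ is large. Increasing $C$ accounts for the remaining values of $m$. ∎

## 8 Proof of Theorem 2.3 and Corollary 2.4

In rank one, the norm $(2g-2)|\cdot|$ is realized by any genus $g$ mapping torus with $b_1=1$. Rank two is Thurston's theorem [20, Corollary to Theorem 6]. For $n\geq3$, choose $m$ with $2^{m-2}>m^C$ and apply Theorem 2.2. This proves Theorem 2.3.

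By [17, Theorem 1.1], the Thurston norm of a class in a closed oriented 3–manifold is the maximum of its pairing with $c_1(\mathfrak s)$, in absolute value, over the spin$^c$ structures $\mathfrak s$ with nonzero totally twisted $\widehat{HF}$. This set of Chern classes is symmetric, so its convex hull is the dual Thurston ball. For the corollary, take the polytope $2Q$ of a norm that is not realized. ∎

## 9 Proof of Lemma 6.1

Start with the surfaces of Lemma 5.1, and put $\rho=\max(\|b\|,\|b'\|)$, which is polynomial. Let $S$ be $S_1$ or $S_2$.

Since $T$ meets $L$ and $N$ in essential surfaces, a lift of $T$ to the universal cover meets a lift of $S$ in at most one line. For a curve $\gamma\subset S$, the number $i(\gamma,\omega)$ is therefore at most the translation length of $\gamma$ on the tree dual to $T$. In particular, it is at most the number of intersections with $T$ of any loop homotopic to $\gamma$ in $X$. The same holds for $T'$.

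By Lemma 5.1(3), $\omega$ and $\omega'$ can be made disjoint from the curves in which $S$ meets the JSJ tori. So it suffices to estimate their intersections in each non-annular piece $\Sigma$ of $S$ cut along these tori.

**The piece $\Sigma$ lies in a hyperbolic piece of $X$.** Otherwise a Seifert piece contributes $1$ or $2$ to $\|a\|$. By (S5), we then have $Q=Q'+[-g,g]$ with $a(g)\in\{\frac12,1\}$.

If $a(g)=1$, no vertex of $Q$ lies in the hyperplane $a=0$. If $a(g)=\frac12$, each such vertex comes from the top or bottom face of $Q'$. These faces are segments, so there are at most four such vertices. But $Q$ has at least six, because $|J|\geq3$.

**The thick part.** Let $Y$ be the hyperbolic piece containing $\Sigma$, with its cusps truncated far out. Comparison with pleated surfaces, together with the least-area theorem of [7], lets us isotope $T\cap Y$ and $T'\cap Y$ to have area at most $C\rho$. By Crofton's formula, a path of length $\ell$ in the thick part of $Y$ can then be perturbed to meet $T\cup T'$ at most $C\rho(\ell+1)$ times.

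Realize $\Sigma$ as a pleated surface, pinching accidental parabolics [21]. Call a curve on $\Sigma$ *thin* if it is pinched or is shorter than a fixed Margulis constant. The thick components of $\Sigma$ have bounded diameter and map into a uniform thick part of $Y$. Each is filled by boundedly many loops of bounded length, and these meet $\omega$ and $\omega'$ at most $C\rho$ times.

**Twisting about a thin curve.** Suppose that a thin curve $\delta$ crosses both $\omega$ and $\omega'$. Its collar maps into a Margulis tube or a cusp, with boundary torus $\Theta$. The ends of the collar lie at bounded distance from $\Theta$, and $\delta$ has a representative of bounded length on $\Theta$.

There is a second curve $\alpha$ on $\Theta$, independent of $\delta$ in $H_1(\Theta)$, of length at most $C\rho$.

- In a tube, let $\alpha$ be the meridian. A lift of $T$ separates the ends of the lifted tube, so $T$ has at least the area of a meridian disk. This bounds the length of $\alpha$.
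- In a cusp, $T$ must meet the corresponding JSJ torus, since it crosses $\delta$. Let $\alpha$ be the common slope of Lemma 5.1(3). The area of $T$ in the cusp bounds the length of $\alpha$.

It follows that a path across the collar is homotopic, up to powers of $\delta$ and $\alpha$, to a path in the thick part of length at most $C\rho$.

In a tube, $\alpha$ is null-homotopic. In a cusp, $\alpha$ commutes with $\delta$ and is elliptic on the trees dual to $T$ and $T'$, so it fixes the axis of $\delta$ pointwise in both trees. A suitable basepoint near $\Theta$ is moved at most $C\rho$ by $\delta$, and hence lies within $C\rho$ of both axes. So any power of $\alpha$ costs at most $C\rho$ further crossings.

We conclude that $\delta$ has a dual curve on $\Sigma$ meeting $\omega$ and $\omega'$ at most $C\rho^2$ times.

These estimates bound the Dehn–Thurston coordinates of $\omega$ and $\omega'$ polynomially, with two exceptions. The first is twisting about a thin curve that misses one of the two states, which has no effect on $i(\omega,\omega')$. The second is the number of components parallel to a thin curve or to $\partial\Sigma$. It therefore suffices to bound the number of components, by a modification that only deletes components from the states.

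**The number of components.** Cut $T$ along $S_1\cup S_2$. The non-annular pieces have at most $3\rho$ boundary curves in all. If $T$ meets the slices in more than $C\rho$ curves, it therefore contains a long chain of consecutive annuli.

Each slice carries at most three isotopy classes of these curves. So the chain crosses some slice twice in the same direction, along parallel curves. These curves have the same co-orientation, because they belong to a state.

Delete the part of the chain between them, reconnect the two ends by an annulus near the slice, and resolve the resulting double curves. The Euler characteristic is unchanged. The class changes by a singular torus, which is null-homologous. After discarding any torus components, we have a taut surface that still satisfies Lemma 5.1(2), and its states are obtained from the old ones by deleting components.

Repeating this for $T$ and $T'$ leaves at most $C\rho$ components in each state, and completes the proof. ∎

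## References

1. I. Agol, Y. Zhang, *Guts in sutured decompositions and the Thurston norm*, arXiv:2203.12095.
2. A. Basmajian, *The orthogonal spectrum of a hyperbolic manifold*, Amer. J. Math. 115 (1993) 1139–1159.
3. M. Bestvina, K.-U. Bux, D. Margalit, *The dimension of the Torelli group*, J. Amer. Math. Soc. 23 (2010) 61–105.
4. A. V. Cigna, *The Thurston norm of graph manifolds*, arXiv:2412.03437.
5. S. K. Donaldson, *Topological field theories and formulae of Casson and Meng–Taubes*, Geom. Topol. Monogr. 2 (1999) 87–102.
6. D. Eisenbud, W. Neumann, *Three-dimensional link theory and invariants of plane curve singularities*, Ann. of Math. Studies 110 (1985).
7. M. Freedman, J. Hass, P. Scott, *Least area incompressible surfaces in 3–manifolds*, Invent. Math. 71 (1983) 609–642.
8. D. Gabai, *Foliations and the topology of 3–manifolds*, J. Differential Geom. 18 (1983) 445–503.
9. J. Hass, S. Wang, Q. Zhou, *On finiteness of the number of boundary slopes of immersed surfaces in 3–manifolds*, Proc. Amer. Math. Soc. 130 (2002) 1851–1857.
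10. A. Hatcher, *The cyclic cycle complex of a surface*, arXiv:0806.0326.
11. M. Hutchings, Y.-J. Lee, *Circle-valued Morse theory, Reidemeister torsion, and Seiberg–Witten invariants of 3–manifolds*, Topology 38 (1999) 861–888.
12. W. Jaco, P. Shalen, *Seifert fibered spaces in 3–manifolds*, Mem. Amer. Math. Soc. 220 (1979); K. Johannson, *Homotopy equivalences of 3–manifolds with boundaries*, Lecture Notes in Math. 761 (1979).
13. T. Kitayama, *A survey of the Thurston norm*, arXiv:2108.08645.
14. P. Kronheimer, T. Mrowka, *Scalar curvature and the Thurston norm*, Math. Res. Lett. 4 (1997) 931–937.
15. T. Mark, *Torsion, TQFT, and Seiberg–Witten invariants of 3–manifolds*, Geom. Topol. 6 (2002) 27–58.
16. U. Oertel, *Homology branched surfaces: Thurston's norm on $H_2(M^3)$*, London Math. Soc. Lecture Note Ser. 112 (1986) 253–272.
17. P. Ozsváth, Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004) 311–334.
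18. N. Pacheco-Tallaj, K. Schreve, N. Vlamis, *Thurston norms of tunnel number-one manifolds*, arXiv:1803.05097.
19. A. K. Sane, *On dual unit balls of Thurston norms*, arXiv:2004.04407.
20. W. Thurston, *A norm for the homology of 3–manifolds*, Mem. Amer. Math. Soc. 339 (1986) 99–130.
21. W. Thurston, *The geometry and topology of three-manifolds*, Princeton lecture notes (1979), Chapters 8 and 9.
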